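\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\title[The complexity of log pairs in characteristic $p$]{A bound for the complexity of log pairs in characteristic $p$ and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 14G17, 14M25, 14K12, 13A35.}
\keywords{complexity, Albanese map, toric varieties, log canonical pairs, positive characteristic.}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
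\newcommand{\Car}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a projective log canonical pair in characteristic $p>0$ with $-(K_X+\Delta)$ nef. We prove that its complexity, computed modulo algebraic equivalence, is at least the dimension of the Albanese image of $X$. We deduce Shokurov's characterisation of projective toric varieties in every dimension and every positive characteristic. Neither resolution of singularities nor the Minimal Model Program is used. We also construct, for each $p$, log Fano pairs of fixed dimension whose class groups have $p$-torsion of arbitrarily large rank.
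\end{abstract}

\maketitle

\section{Introduction}

A projective toric variety $X$ has $\dim X+\rho(X)$ invariant prime divisors, where $\rho(X)$ is the rank of the group of Weil divisors modulo algebraic equivalence. Shokurov conjectured that this case is extremal (\cite{Sho00}): if $(X,\Delta=\sum a_iD_i)$ is log canonical and $-(K_X+\Delta)$ is nef, then $\sum a_i\le\dim X+\rho(X)$, and equality forces $X$ to be toric. After partial results (\cite[18.22]{Kol92}, \cite{KM99, Sho00, Pro01}), the conjecture was proved in characteristic $0$ by Brown, McKernan, Svaldi and Zong (\cite{BMSZ18}), and its relative version by Moraga and Svaldi (\cite{MS21}).

These proofs rely on dlt modifications and on finite generation of Cox rings. In characteristic $p$ such tools are available only in low dimension, and the vanishing theorems behind them are false (\cite{CT19, Tot19}). The aim of this article is to prove the conjecture for projective pairs in positive characteristic. Our main result is a stronger inequality, which accounts for the divisors algebraically equivalent to zero. We write $\alb(X)$ for the dimension of the image of the rational Albanese map of $X$.

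\begin{thm}[See Section \ref{s-bound}]\label{t-main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $(X,\Delta=\sum a_iD_i)$ be a projective log canonical pair over $k$ such that $-(K_X+\Delta)$ is nef. Let $\rho$ be the rank of the group generated by the $D_i$ modulo algebraic equivalence. Then
\[ \dim X+\rho-\sum a_i\ \ge\ \alb(X). \]
\end{thm}

The left-hand side is the \emph{complexity} of the pair. Equality holds for the product of a toric pair and an abelian variety.

As in \cite{BMSZ18}, we work on a multisection ring, but we do not know it to be Noetherian. The Cartier operator and the pigeonhole proof of the Brian\c{c}on--Skoda theorem (\cite{HH90}) give a filtration of small log discrepancy, which we refine to a valuation. The Albanese variety enters through its multiplication maps, which make its polarisation arbitrarily small.

In Section \ref{s-app} we describe the pairs of complexity less than one.

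\begin{thm}\label{t-toric}
Let $(X,\Delta=\sum a_iD_i)$ be as in Theorem \ref{t-main}. Let $\rho'\le\rho(X)$ be the rank of the group generated by $K_X$ and the $D_i$ modulo algebraic equivalence. If
\[ \sum a_i>\dim X+\rho'-1, \]
then $X$ is a toric variety, with a toric boundary containing $\lfloor\Delta\rfloor$.
\end{thm}

Theorems \ref{t-main} and \ref{t-toric} contain Shokurov's conjecture as stated above. We do not treat its relative version. Also, the result of \cite{BMSZ18} allows $\rho$ in place of $\rho'$ in Theorem \ref{t-toric}; the two numbers agree when $K_X+\Delta\sim_\R0$. In that case we obtain the following.

\begin{cor}[See Subsection \ref{ss-units}]\label{c-units}
Let $(X,D)$ be a projective log canonical pair over $k$, with $D$ reduced and $K_X+D\sim_\Q0$. Then
\[ \rank\big(\MO(X\setminus D)^\times/k^\times\big)+\alb(X)\le\dim X. \]
The rank equals $\dim X$ if and only if $(X,D)$ is a toric pair.
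\end{cor}

Finally we discuss torsion in the class group. In characteristic $0$, the Cox ring of a log Fano variety has klt singularities (\cite{GOST15}), and the number of generators of the torsion of its class group is bounded in terms of the dimension (\cite{BFMS22}). Both statements fail for the Keel--McKernan surfaces in characteristic $2$ (\cite{KM99, CT19}). We show that they fail in every positive characteristic.

\begin{thm}[See Section \ref{s-examples}]\label{t-examples}
Let $r$ be the least positive integer with $r(r-1)/2\ge p-1$. For every $s\ge3$ there is a $\Q$-factorial projective klt pair $(X,\Delta)$ of dimension $r$ over $k$ such that $-(K_X+\Delta)$ is ample and $\Cl(X)$ contains $(\Z/p)^{s-1}$.
\end{thm}

\section{Preliminaries}

\subsection{Notation}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q=p^e$. Varieties have positive dimension. A \emph{pair} $(X,\Delta=\sum a_iD_i)$ consists of a normal variety and an $\R$-divisor such that $K_X+\Delta$ is $\R$-Cartier; the $D_i$ are distinct prime divisors and $a_i>0$. Singularities of pairs are defined using all divisors over $X$, as in \cite{Kol13}.

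For $X$ normal and projective, $\alpha\colon X\dashrightarrow\Alb(X)$ is the universal rational map to an abelian variety. It is defined on the smooth locus $X_{\mathrm{reg}}$. Every class in $\Cl(X)$ algebraically equivalent to zero has the form $\alpha^*P$ with $P\in\Pic^0(\Alb(X))$ (\cite[Chapter VI, \S1]{Lan59}).

Let $K/k$ be a finitely generated field of transcendence degree $n$. A \emph{$p$-basis} is a tuple $x\in K^n$ with $dx:=dx_1\wedge\dots\wedge dx_n\ne0$. We put $\dlog x=dx/(x_1\cdots x_n)$. The Cartier operator on $n$-forms is
\[ \Car\Big(\sum_{0\le\beta_i<p}g_\beta^p\,x^\beta\dlog x\Big)=g_0\dlog x, \]
and it does not depend on $x$ (\cite[\S1.3]{BK05}). Let $S$ be a regular domain, essentially of finite type over $k$, with fraction field $K$, and let $\omega_S=\Omega^n_{S/k}$. Since regular rings are strongly $F$-regular (\cite{HH89}), for every nonzero submodule $I\subset\omega_S$ we have
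\begin{equation}\label{e-freg}
\Car(\omega_S)=\omega_S\qquad\text{and}\qquad\Car^e(I)=\omega_S\ \text{ for } e\gg0.
\end{equation}
For an $n$-form $\eta\neq0$, define $\varphi_\eta\colon K\to K$ by $\varphi_\eta(f)\eta=\Car(f\eta)$. It is additive, it satisfies $\varphi_\eta(g^pf)=g\varphi_\eta(f)$, and it fixes $\dlog x/\eta$ for every $p$-basis $x$.

\subsection{Log discrepancies of real valuations}
All valuations are real-valued and trivial on $k$. We say that $v$ is \emph{monomial} in $x_1,\dots,x_r$ if $v(\sum c_\beta x^\beta)=\min_{c_\beta\ne0}v(x^\beta)$ for all polynomials over $k$.

\begin{definition}
For a valuation $v$ of $K$ and an $n$-form $\eta\ne0$, set
\[ A(v;\eta)=\sup\{v(\eta/\dlog x) : x\text{ is a $p$-basis}\}\in\R\cup\{\infty\}. \]
\end{definition}

This is the logarithmic form of Temkin's K\"ahler seminorm (\cite{Tem16}), and it is closely related to Canton's log discrepancy (\cite{Can20}). Density results of the type proved below appear in \cite{JM12, Tem16}. We give complete proofs, as we cannot use resolutions. The following properties are immediate.
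\begin{enumerate}
\item[(a)] $A(v;g\eta)=A(v;\eta)+v(g)$.
\item[(b)] If $v=c\cdot\ord_E$ is divisorial, then $A(v;\eta)=c(1+\ord_E\eta)$. Indeed, $\dlog x$ has at most a simple pole along $E$, and it has one for suitable $x$.
\item[(c)] If $v'$ extends $v$ to a finite separable extension of $K$, then $A(v';\eta)\ge A(v;\eta)$.
\item[(d)] If $K=k(x)$ and $v$ is monomial in $x$, then $A(v;\dlog x)=0$. Indeed, the derivations $x_i\partial/\partial x_i$ do not decrease $v$.
\end{enumerate}

\begin{lemma}\label{l-trace}
If $A(v;\eta)\le a<\infty$, then $v(\varphi_\eta f)\ge v(f)/p-(1-1/p)a$ for all $f\in K$.
\end{lemma}

\begin{proof}
Write $\eta=h\dlog x$ with $v(h)\ge A(v;\eta)-\eps$, and let $\vartheta_i=x_i\partial/\partial x_i$. Replacing $x_i$ by $f$ multiplies $\dlog x$ by $\vartheta_if/f$. Hence $v(\vartheta_if)\ge v(f)-\eps$ for all $f$. Since
\[ (h\,\varphi_\eta f)^p=\prod_i(1-\vartheta_i^{p-1})(fh), \]
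we get $v(\varphi_\eta f)\ge v(f)/p-(1-1/p)v(h)-n\eps$. Now use $v(h)\le a$ and let $\eps\to0$.
\end{proof}

\begin{lemma}\label{l-lift}
Let $v$ be a nontrivial valuation of $K$ with $a=A(v;\eta)<\infty$. Let $x$ be a $p$-basis, $K_0=k(x)$, $v_0=v|_{K_0}$ and $a_0=A(v_0;dx)$. Fix $\eps>0$ and a finite set $S\subset K^\times$. Let $u$ be a valuation of $K_0$ with $A(u;dx)\le a_0+\eps$. If $u$ is close enough to $v_0$ on a suitable finite set, independent of $u$, then $u$ has an extension $v'$ to $K$ such that
\[ |v'(g)-v(g)|\le2\eps\ \text{ for } g\in S,\qquad A(v';\eta)\le a+7\eps. \]
\end{lemma}

\begin{proof}
The extension $K/K_0$ is finite and separable, and $a_0<\infty$ by (a) and (c). Put $\psi=\varphi_{dx}$ on $K_0$.

\textbf{Step 1.} Let $\eta'\neq0$ be an $n$-form on $K$ and let $(b_i)$ be a $K_0$-basis of $K$. There are $c_{ij}\in K_0$ with $\varphi_{\eta'}(gb_i)=\sum_j\psi(gc_{ij})b_j$ for all $g\in K_0$. Suppose that a valuation $u$ of $K_0$ and real numbers $a_1,a',\beta_i$ satisfy $A(u;dx)\le a_1$ and
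\begin{equation}\label{e-finite}
u(c_{ij})\ge\beta_i-p\beta_j+(p-1)(a_1-a')\qquad\text{for all } i,j.
\end{equation}
Set $\nu(\sum g_ib_i)=\min_i(u(g_i)+\beta_i)$. Lemma \ref{l-trace} gives $\nu(\varphi_{\eta'}f)\ge\nu(f)/p-(1-1/p)a'$. Thus $\nu(f)\ge-a'$ whenever $\varphi_{\eta'}f=f$. Consequently every extension $u'$ of $u$ with $u'(b_i)\ge\beta_i-\eps$ for all $i$ satisfies $A(u';\eta')\le a'+\eps$. In particular $A$ is finite on every extension of $v_0$.

\textbf{Step 2.} Let $w_u$ be the minimum of the extensions of $u$ to $K$, and let $w=w_{v_0}$. If $f$ has characteristic polynomial $T^m+\sum c_jT^{m-j}$, then $w_u(f)=\min_ju(c_j)/j$. So $w_u(f)$ depends continuously on finitely many values of $u$.

By weak approximation, choose $h\in K$ with $v(h)=0$ and with very large value at the other extensions of $v_0$. Put $\eta'=\eta/h$. We may assume that $A(\,\cdot\,;\eta')\le a$ on all extensions of $v_0$, that $w(h)=0$, and that $w(hg^{\pm1})=\pm v(g)$ for $g\in S$.

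Coordinates in a fixed basis of $K/K_0$ are traces against the dual basis. Hence $\sum w(b_i)-v_0(\det(b_i))$ is bounded above as $(b_i)$ runs over all bases. Choose a basis within $\eps$ of the supremum and set $\beta_i=w(b_i)$. Exchanging $b_j$ with $\sum g_ib_i$ shows that
\[ w\Big(\sum g_ib_i\Big)\le v_0(g_j)+\beta_j+\eps\qquad\text{for all } j. \]

Choose $f_0\in K_0^\times$ with $\psi(f_0)=f_0$ and $v_0(f_0)\le-a_0+\eps$. If $c_{ij}\ne0$, the $j$-th coordinate of $\varphi_{\eta'}(f_0b_i/c_{ij})$ is $f_0$. Lemma \ref{l-trace}, applied to the extensions of $v_0$, gives
\[ v_0(f_0)+\beta_j+\eps\ \ge\ \frac{v_0(f_0)-v_0(c_{ij})+\beta_i}{p}-\Big(1-\frac1p\Big)a. \]
Therefore $v_0(c_{ij})\ge\beta_i-p\beta_j+(p-1)(a_0-a-3\eps)$.

\textbf{Step 3.} Suppose that $u$ is within $\eps$ of $v_0$ on the nonzero $c_{ij}$, and that $w_u$ is within $\eps$ of $w$ on the elements $b_i$, $h$ and $hg^{\pm1}$. Then (\ref{e-finite}) holds with $a_1=a_0+\eps$ and $a'=a+5\eps$. Choose an extension $v'$ of $u$ with $v'(h)\le\eps$. Then $\pm v'(g)\ge\pm v(g)-2\eps$ for $g\in S$, and $A(v';\eta)\le a+7\eps$ by Step 1.
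\end{proof}

For an $\R$-Cartier divisor $C$ on a projective variety, $v(C)$ is defined by local equations at the centre of $v$.

\begin{proposition}\label{p-lc}
Let $(X,\Delta)$ be a projective log canonical pair with $K_X=\dv\omega$. Then $A(v;\omega)\ge v(K_X+\Delta)$ for every valuation $v$ of $K=k(X)$.
\end{proposition}

\begin{proof}
This holds for the trivial valuation, and by (b) for divisorial ones. If $C$ is very ample and $(f_i)$ is a basis of $H^0(X,C)$, then $v(C)=-\min v(f_i)$. So $v(K_X+\Delta)$ depends continuously on finitely many values of $v$. It therefore suffices to approximate a nontrivial $v$ with $A(v;\omega)<\infty$ by divisorial valuations, on any finite set and with arbitrarily small increase of $A$.

We use descending induction on the largest $r\le n$ such that $v$ is monomial in some $x_1,\dots,x_r$. Take a $p$-basis $z$ and $g\in K$ with $v(g)\gg0$. Replace $x_i$ by $x_i+g^pz_i$ for $i\le r$, and put $x_i=z_i$ for $i>r$. Then $v$ is still monomial in $x_1,\dots,x_r$. Moreover $dx/dz$ is a monic polynomial in $g^p$, so we may assume that $x$ is a $p$-basis. Let $v_0=v|_{k(x)}$.

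\textbf{Case i).} Suppose $r=n$. Apply Lemma \ref{l-lift} and (d) to a nontrivial monomial valuation $u$ whose weights are rational and close to those of $v_0$. Its extensions are divisorial.

\textbf{Case ii).} Suppose $r<n$. For $f\in k[x]$ write $f(x_1,\dots,x_{n-1},x_n+\xi)=\sum f_j\xi^j$, and for $s\in\R$ put
\[ u_s(f)=\min_j\,(v_0(f_j)+js). \]
This defines a valuation of $k(x)$. Put $a_0=A(v_0;dx)$. The inequality $A(u;dx)\le a_0$ is equivalent to
\[ u\big(\det(\partial g_i/\partial x_l)\big)\ge\sum_i u(g_i)-a_0\qquad\text{for all } g_1,\dots,g_n\in k[x]. \]
The Jacobian is multilinear and commutes with translation, so $A(u_s;dx)\le a_0$.

The function $u_s(f)$ is continuous and nondecreasing in $s$, and it equals $v_0(f)$ for $s\gg0$. Let $s_0=\inf\{s:u_s=v_0\}\in[v_0(x_n),\infty]$. Then $u_s\to v_0$ pointwise as $s$ increases to $s_0$. Take $s<s_0$ outside the $\Q$-span of the values of $v_0$. Some $f$ has $u_s(f)\neq v_0(f)$, and then $u_s(f)$ lies outside this span. Hence $u_s$ is monomial in $x_1,\dots,x_r,f$. We conclude by Lemma \ref{l-lift} and induction.
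\end{proof}

\subsection{Filtrations}
A \emph{filtration} on a $k$-algebra $B$ is a function $w\colon B\to\R\cup\{\infty\}$ such that $w(0)=\infty$, $w=0$ on $k^\times$, $w(f+g)\ge\min(w(f),w(g))$ and $w(fg)\ge w(f)+w(g)$. It is a \emph{semivaluation} if the last inequality is always an equality. The limit $\bar w(f)=\lim w(f^j)/j\ge w(f)$ is again a filtration, and it is \emph{radical}: $\bar w(f^j)=j\bar w(f)$.

Let $\varphi\colon B\to B$ be additive with $\varphi(g^pf)=g\varphi(f)$. Given $c\in B$ and $a,C\in\R$, we consider the condition
\begin{equation}\label{e-star}
w(\varphi^e(cf))\ge\frac{w(f)-C}{q}-a\qquad\text{for all } f\in B\text{ and } e\ge1.
\end{equation}
The next argument adapts Berkovich's proof that the spectrum of a Banach ring is nonempty (\cite[Theorem 1.2.1]{Ber90}).

\begin{lemma}\label{l-extract}
Let $w$ be a radical filtration, finite and additive on a multiplicative set $S\subset B$. There is a semivaluation $v\ge w$ with $v=w$ on $S$. If $w$ satisfies \emph{(\ref{e-star})}, then $v$ can be chosen to satisfy it too.
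\end{lemma}

\begin{proof}
Put $w_S(f)=\sup_{g\in S}(w(fg)-w(g))$. The expression does not decrease when $g$ is replaced by a multiple in $S$. It follows that $w_S\ge w$ is a radical filtration and that $w_S(fg)=w_S(f)+w(g)$ for $g\in S$. The identity $g\,\varphi^e(cf)=\varphi^e(cfg^q)$ shows that (\ref{e-star}) passes to $w_S$.

By Zorn's lemma there is a maximal radical filtration $v\ge w_S$ with $v(fg)=v(f)+w(g)$ for $g\in S$, satisfying (\ref{e-star}) if $w$ does. If $v(h)<\infty$, apply the same construction to $v$ and the powers of $h$. By maximality the result is $v$, so $v(fh)=v(f)+v(h)$ for all $f$. This equality is clear if $v(h)=\infty$.
\end{proof}

\subsection{Multisection rings}\label{ss-rings}
Let $X$ be a normal projective variety of dimension $n$ with function field $K$. Fix an ample Cartier divisor $H$ and a canonical divisor $K_X=\dv\omega$. Let $\Lambda$ be a finitely generated group of Weil divisors containing $K_X$. We grade by divisors rather than by classes, so $\Lambda$ is free. Set
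\[ R=\bigoplus_{D\in\Lambda}H^0(X,D)\,\chi^D\ \subset\ K[\Lambda]. \]
The ring $R$ is integrally closed in the fraction field $K(\Lambda)$ of $K[\Lambda]$. If $H\in\Lambda$, then $K(\Lambda)$ is the fraction field of $R$.

A \emph{homogeneous element} is a nonzero $f\chi^D\in R$. Its divisor is $\dv f+D\ge0$ and its \emph{degree} is $\deg D=D\cdot H^{n-1}\ge0$. The part of degree zero is a Laurent polynomial ring $R_0=k[u_1^{\pm1},\dots,u_l^{\pm1}]$, where the $u_i$ are homogeneous and $l$ is the rank of the subgroup $\Lambda_0\subset\Lambda$ of principal divisors. We write $\kappa=k(u)$ and $R_\kappa=R\otimes_{R_0}\kappa$.

The ring $R$ is the ring of functions on the smooth variety
\[ Y=\Spec_{X_{\mathrm{reg}}}\bigoplus_{D\in\Lambda}\MO(D), \]
a torsor over $X_{\mathrm{reg}}$ under the torus $\Spec k[\Lambda]$. The form $\Omega=\chi^{-K_X}\,\omega\wedge\dlog\chi$ generates $\omega_Y$; here $\dlog\chi$ is formed with a basis of $\Lambda$. Hence $\varphi=\varphi_\Omega$ preserves $R$ and all its localisations. If $f$ and $\varphi^e(f)\neq0$ are homogeneous for the degree, then
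\begin{equation}\label{e-degree}
\deg\varphi^e(f)=\frac{\deg f-\deg K_X}{q}+\deg K_X\ \ge\ \frac{\deg f}{q}-|\deg K_X|.
\end{equation}

\begin{lemma}\label{l-lower}
Let $(X,\Delta=\sum a_iD_i)$ be log canonical with $-(K_X+\Delta)$ nef. Assume that $\Lambda$ contains $H$ and the $D_i$. Let $v$ be a semivaluation on $K[\Lambda]$ which is nonnegative on $R$. Let $\Lambda'\subset\Lambda$ be a subgroup containing $K_X$ such that $v$ restricts to a valuation on $K[\Lambda']$, and let $\Omega'$ be the form attached to $\Lambda'$. Then
\[ A(v;\Omega')\ge\sum a_i\,v(\chi^{D_i}). \]
\end{lemma}

\begin{proof}
Extend $\lambda(D)=v(\chi^D)$ linearly to $\Lambda_\R$. If $C\in\Lambda$ is Cartier and globally generated, a section not vanishing at the centre of $v|_K$ has value $\lambda(C)-v(C)$. So $\lambda(C)\ge v(C)$. This inequality extends to ample $\R$-Cartier divisors in $\Lambda_\R$ by linearity, and to nef ones by adding $\eps H$. Hence $v(K_X+\Delta)\ge\lambda(K_X+\Delta)$.

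A $p$-basis of $K$ together with the characters of a basis of $\Lambda'$ is a $p$-basis of $K(\Lambda')$. By Proposition \ref{p-lc},
\[ A(v;\Omega')\ge A(v|_K;\omega)-\lambda(K_X)\ge v(K_X+\Delta)-\lambda(K_X)\ge\lambda(\Delta).\qedhere \]
\end{proof}

\section{A lower bound for the complexity}\label{s-bound}

We first construct valuations of small log discrepancy. Keep the notation of Subsection \ref{ss-rings}, with $H\in\Lambda$, and fix:
\begin{enumerate}
\item homogeneous elements $x_1,\dots,x_N\in R$, with $b:=\min\deg x_i>0$;
\item homogeneous elements $z_1,\dots,z_m\in R$, all of degree $\theta b>0$, where $m=0$ is allowed;
\item a real number $0\le\delta\le1/b$.
\end{enumerate}
Let $G$ be the group generated by the nonzero elements $P(z)$, where $P$ is a form over $\kappa$. The localisation $B=R_\kappa[G]$ is graded by the degree. A \emph{term} is a product $r\,g\,x^\beta$, where $r\in R_\kappa$ is homogeneous for the degree, $g\in G$ and $\beta\in\Z_{\ge0}^N$. Its \emph{weight} is
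\[ \delta\deg r+\frac{\deg g}{b}+|\beta|. \]
Let $\F^s\subset B$ be the additive span of the terms of weight at least $s$, and put $w(f)=\sup\{s:f\in\F^s\}$. Since $\F^s$ lies in degrees at least $bs$, the function $w$ is a filtration and $\bar w$ is finite on $B\setminus\{0\}$.

\begin{definition}
A set $J\subset\{1,\dots,N\}$ is \emph{dependent} if some nonempty sum $\sum g_\beta x^\beta$ lies in $\F^{s+\sigma}$ with $\sigma>0$, where the $\beta$ are distinct and supported in $J$, the $g_\beta$ lie in $G$, and every summand has weight $s$.
\end{definition}

If the $x_j$, $j\in J$, are algebraically dependent over $\kappa(z)$, then $J$ is dependent. Indeed, take a relation with coefficients in $\kappa[z]$ which is homogeneous for the degree, and keep its summands of least weight.

\begin{proposition}\label{p-valuation}
Suppose that every set of $d+1$ indices is dependent. Then there is a valuation $v\ge w$ of $K(\Lambda)$ with
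\[ A(v;\Omega)\le a:=d+m\theta+\delta\,|\deg K_X|. \]
In particular $v\ge0$ on $R$ and $v(x_i)\ge1$ for all $i$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} For each set $J$ of $d+1$ indices, choose a sum as in the definition and let $\gamma_J$ be its lexicographically largest exponent. Dividing by $g_{\gamma_J}$, we can write $x^{\gamma_J}$ as a sum of terms of the same weight with smaller exponents, modulo $\F^{|\gamma_J|+\sigma}$. We may take the same $\sigma>0$ for all $J$.

Let $\gamma\geq1$ bound the entries of all the $\gamma_J$. Call a term \emph{reduced} if at most $d$ entries of its exponent are $\ge\gamma$. The monomial of a non-reduced term is divisible by some $x^{\gamma_J}$. By induction on the lexicographic order, $\F^s$ is spanned modulo $\F^{s+\sigma}$ by reduced terms of weight at least $s$. Iterating, the same holds modulo $\F^{s'}$ for every $s'$.

\textbf{Step 2.} Consider a term $rgx^\beta$ of weight at least $s$. Write $\beta=q\beta'+\beta''$ with $0\le\beta_i''<q$. Write $g=P(z)/Q(z)^q$ with $P,Q$ forms, and expand $P$ in monomials. This expresses $g$ as a sum of elements $\lambda g_1^qz^\mu$ of degree $\deg g$, with $\lambda\in\kappa$, $g_1\in G$ and $0\le\mu_j<q$. We have
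\[ \varphi^e(r\lambda g_1^qz^\mu x^\beta)=\varphi^e(\lambda rz^\mu x^{\beta''})\,g_1x^{\beta'}. \]
The first factor lies in $R_\kappa$, and $\deg g_1/b\ge\deg g/(qb)-m\theta$. By (\ref{e-degree}), the right-hand side is zero or a term of weight at least
\[ \frac{s-|\beta''|}{q}-m\theta-\delta\,|\deg K_X|. \]
Now $|\beta''|\le dq+N\gamma$ for reduced terms, and $|\beta''|\le Nq$ for all terms. Using Step 1 with $s'=s+Nq$, we obtain
\begin{equation}\label{e-skoda}
w(\varphi^ef)\ge\frac{w(f)-N\gamma}{q}-a\qquad\text{for all } f\in B\text{ and } e\ge1.
\end{equation}

\textbf{Step 3.} Let $c_0\in R$ be a nonzero section of a positive multiple of $H$ vanishing on the singular locus of $X$. Then $R[1/c_0]$ is a smooth $k$-algebra, and $\Omega$ generates its canonical module. By (\ref{e-freg}), for every nonzero $f\in R$ there is an $e$ such that $\varphi^e(fR)$ contains a power of $c_0$. Also, $\varphi(R)$ contains a positive power $c_1$ of $c_0$.

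Put $c=c_1^2$. Since $\varphi(c_1^2R)\supset\varphi(c_1^pR)=c_1\varphi(R)$, induction gives $c=\varphi^e(r_e)$ with $r_e\in R$, for every $e$. Apply (\ref{e-skoda}) to $cf=\varphi^e(r_ef^q)$ and let $e\to\infty$. This gives $w(cf)\ge\bar w(f)-a$. Using (\ref{e-skoda}) again, we see that $\bar w$ satisfies (\ref{e-star}) with $C=a+N\gamma$.

By Lemma \ref{l-extract} there is a semivaluation $v\ge\bar w$ satisfying (\ref{e-star}) with $v(c)<\infty$. If $v(f)=\infty$ for some nonzero $f\in R$, then $v$ is infinite on every $\varphi^e(cfR)$, hence on $c_0$. This is impossible. So $v$ is a valuation. Clearing denominators by $q$-th powers, (\ref{e-star}) holds on all of $K(\Lambda)$.

Finally, if $\varphi(f)=f$, apply (\ref{e-star}) to $f/c$ and let $e\to\infty$. We get $v(f)\ge-a$, and therefore $A(v;\Omega)\le a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $n=\dim X$ and $h=\alb(X)$. We may assume that $\Delta$ has $N\ge1$ components. We number them so that $D_1,\dots,D_\rho$ are independent modulo algebraic equivalence. Since $\Pic^0(\Alb(X))$ is divisible, it has elements $P_i$ such that
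\begin{equation}\label{e-span}
D_i-\alpha^*P_i\in\Q D_1+\dots+\Q D_\rho\qquad\text{in }\Cl(X)_\Q.
\end{equation}

\textbf{Case i).} Suppose $h=0$, so that $\Alb(X)=0$. Let $\Lambda$ contain $K_X$, $H$ and the $D_i$, and put $x_i=\chi^{D_i}$. By (\ref{e-span}), each $x_i$ is algebraic over the compositum $K\cdot\kappa(x_1,\dots,x_\rho)$. So any $n+\rho+1$ indices are dependent. Proposition \ref{p-valuation}, with $m=\delta=0$, and Lemma \ref{l-lower} give $\sum a_i\le n+\rho$.

\textbf{Case ii).} Suppose $h>0$. Let $\ell\ne p$ be a prime. Pull back multiplication by $\ell$ on $\Alb(X)$ to $X_{\mathrm{reg}}$, choose a connected component, and let $\pi\colon X'\to X$ be the normalisation of $X$ in it. Then $\pi$ is \'etale over $X_{\mathrm{reg}}$, and there is a map $\alpha'\colon X'\dashrightarrow\Alb(X)$ with $\alpha\circ\pi=[\ell]\circ\alpha'$. We have $K_{X'}+\pi^*\Delta=\pi^*(K_X+\Delta)$. The pair $(X',\pi^*\Delta)$ is log canonical by (b), (c) and Proposition \ref{p-lc}. On $X'$ we compute degrees with $\pi^*H$.

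Fix the cube $M$ of a symmetric ample line bundle on $\Alb(X)$, independently of $\ell$. Then $M\otimes P$ is very ample for all $P\in\Pic^0(\Alb(X))$. The image of $\alpha'$ has dimension $h$. So we can choose sections $z_0,\dots,z_h$ of $\alpha'^*M$ whose ratios $z_j/z_0\in k(X')$ are algebraically independent. For $1\le i\le N$, choose a nonzero section $z_i'$ of $\alpha'^*(M\otimes[\ell]^*P_i)$.

Take a group $\Lambda$ of divisors on $X'$ containing $K_{X'}$, $\pi^*H$ and the components of $\pi^*\Delta$. Enlarge it so that these $m=h+1+N$ sections are elements of $R$, and put $x_i=\chi^{\pi^*D_i}$. Classes pulled back from $\Pic^0(\Alb(X))$ have degree zero, and $[\ell]^*M\simeq M^{\ell^2}$. So all $m$ sections have degree $\ell^{-2}\deg\pi\cdot\deg\alpha^*M>0$. As $\deg x_i\ge\deg\pi$, we get
\[ \theta\le\ell^{-2}\deg\alpha^*M. \]

By (\ref{e-span}), the element $x_iz_0/z_i'$ is algebraic over $k(X')\cdot\kappa(x_1,\dots,x_\rho)$. The field $\kappa(z,z')$ contains $h$ algebraically independent elements of $k(X')$. Hence $\kappa(z,z',x_1,\dots,x_N)$ has transcendence degree at most $n-h+\rho$ over $\kappa(z,z')$. Proposition \ref{p-valuation}, with $\delta=0$, and Lemma \ref{l-lower} on $X'$ give a valuation $v$ with
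\[ \sum a_i\le\sum a_i\,v(x_i)\le A(v;\Omega)\le n-h+\rho+m\,\ell^{-2}\deg\alpha^*M. \]
Since $m$ does not depend on $\ell$, we conclude by letting $\ell\to\infty$.
\end{proof}

\section{Applications}\label{s-app}

\subsection{Characterisation of toric varieties}
We begin with a Jacobian criterion. In the notation of Subsection \ref{ss-rings}, let $d$ be the transcendence degree of $K(\Lambda)$ over $\kappa$. For homogeneous $t_1,\dots,t_d\in R$, put
\[ J(t_1,\dots,t_d)=\frac{dt_1\wedge\dots\wedge dt_d\wedge du}{\Omega}. \]
This is zero or a homogeneous element of $R$.

\begin{lemma}\label{l-jacobian}
Suppose that $t_1,\dots,t_d$ have positive degree and that $J(t)$ is a unit. Then $R=R_0[t_1,\dots,t_d]$. Moreover $X$ is toric, and its invariant prime divisors are the divisors $T_j$ of the $t_j$.
\end{lemma}

\begin{proof}
The functions $(t,u)$ are \'etale coordinates on $Y$. So every $f\in R$ is uniquely a sum $\sum f_{\beta\mu}^q\,t^\beta u^\mu$ with $f_{\beta\mu}\in R$ and exponents in $[0,q-1]$. If $f$ is homogeneous and $q>\deg f$, then all the $f_{\beta\mu}$ lie in $R_0$. Thus $R=R_0[t]$. Its fraction field is $K(\Lambda)$, because $R$ is integrally closed in this algebraic extension.

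The map $Y\to\Spec R$ is \'etale and birational, hence an open immersion. Its complement has codimension at least two, since $R=\MO(Y)$ is factorial. Let $\mathsf M$ be the lattice of Laurent monomials in $(t,u)$ which lie in $K$. Passing to the quotient by $\Spec k[\Lambda]$, we see that $X_{\mathrm{reg}}\setminus\bigcup T_j$ is open in the torus $\Spec k[\mathsf M]$, with complement of codimension at least two. We also see that $T_j$ is prime and that $\ord_{T_j}$ is a monomial valuation on $k[\mathsf M]$.

Therefore the $T_j$ generate $\Cl(X)$, and each $H^0(X,\sum b_jT_j)$ is spanned by elements of $\mathsf M$. The section ring of an ample divisor $\sum b_jT_j$ is then a semigroup ring, so $X$ is toric with boundary $\sum T_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-toric}]
By Theorem \ref{t-main} we have $\alb(X)=0$. So algebraic and linear equivalence of Weil divisors agree on $X$.

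Let $\Lambda$ be generated by $K_X$, $H$ and the $D_i$. Let $\Lambda'\subset\Lambda$ be generated by $K_X$, the $D_i$ and $\Lambda_0$. We denote by $R'$ and $\Omega'$ the objects attached to $\Lambda'$, and by $\m\subset R'_\kappa$ the ideal of elements of positive degree. Then $R'_0=R_0$, and $K'=K(\Lambda')$ has transcendence degree $d=\dim X+\rho'$ over $\kappa$.

\textbf{Step 1: a divisorial valuation.} Consider the filtration $w$ of Section \ref{s-bound} for $x_i=\chi^{D_i}$ and $m=0$. Take $\delta>0$ so small that $d-1+\delta|\deg K_X|<\sum a_i$. By Proposition \ref{p-valuation} and Lemma \ref{l-lower}, some set of $d$ indices is not dependent. Let $y_1,\dots,y_d$ be the corresponding $x_i$. Then $\bar w(P(y))=\deg P$ for every nonzero form $P$ over $\kappa$.

By Lemma \ref{l-extract}, there is a semivaluation $v\ge w$ on $R_\kappa$ with $v(P(y))=\deg P$ for all such $P$. In particular the $y_j$ are algebraically independent over $\kappa$, and $v>0$ on $\m$. So $K'$ is finite over $\kappa(y)$, and it is the fraction field of $R'$.

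Every nonzero element of $R'_\kappa$ divides a nonzero element of $\kappa[y]$. Hence $v$ is a valuation on $K'$. It is divisorial, since it extends the order of vanishing on $\kappa[y]$. Every element of $K^\times$ is a ratio of homogeneous elements of $R'$. So every prime divisor of $X$ occurs in the divisor of such an element, and every homogeneous element of $R$ divides one of $R'$. Thus $v$ extends to $K[\Lambda]$, and Lemma \ref{l-lower} gives $A(v;\Omega')>d-1$. By (a) and (b), the form $\eta=\Omega'/y_1^{d-1}$ has no pole along $v$.

\textbf{Step 2: the valuation ring.} Put $\zeta_j=y_j/y_1$ and $L=\kappa(\zeta_2,\dots,\zeta_d)$. The ring $S$ generated by $R'$ and $L$ lies in the valuation ring $\MO_v$. Since $S=L+\m S$, the centre of $v$ is the maximal ideal $\mathfrak n=\m S$, with residue field $L$.

The ring $S$ is stable under $\varphi_\eta$. Indeed, for $r\in R'$ and $0\le\mu_j<p$,
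\[ \varphi_\eta(r\,\zeta^{p\beta+\mu})=\zeta^\beta\,\varphi_{\Omega'}\big(r\,\zeta^\mu y_1^{(d-1)(p-1)}\big)\in\zeta^\beta R', \]
and $S$ is a localisation of $R'[\zeta]$.

Choose a finitely generated $L$-subalgebra $S_0\subset S$ with fraction field $K'$. Its normalisation $S_1$ is a Dedekind domain, and $\MO_v$ is a localisation of $S_1$. Consider the fractional ideal $I=\omega_{S_1}/\eta$, and let $\mathfrak c$ be the conductor of $S_0\subset S_1$. By (\ref{e-freg}), for $e\gg0$ we have
\[ I=\varphi_\eta^e(I\cap\mathfrak c)\subset S\subset\MO_v. \]
As $\eta$ has no pole along $v$, it follows that $\eta$ generates $\omega_{\MO_v}$ and that $I$ contains an element $f$ with $v(f)=0$. Then $fS_1\subset S$ and $f\notin\mathfrak n$. Hence $S_{\mathfrak n}=\MO_v$.

\textbf{Step 3: coordinates.} By Step 2, the ring $\MO_v$ has residue field $L=k(u,\zeta)$ and a homogeneous uniformiser $t\in R'$ of positive degree. So $dt\wedge d\zeta_2\wedge\dots\wedge d\zeta_d\wedge du$ generates $\omega_{\MO_v}$. Its ratio with $\eta$ is
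\[ \sum_{j=1}^d\pm\,\zeta_j\,J(t,y_1,\dots,\widehat{y_j},\dots,y_d), \]
where $J$ is computed with $\Omega'$. One of these Jacobians therefore has value $0$. It has degree zero, so it is a unit of $R'$. By Lemma \ref{l-jacobian}, $X$ is toric and $R'_\kappa$ is a polynomial ring. Moreover $\Lambda'$ surjects onto $\Cl(X)$, so $\Lambda'=\Lambda$.

\textbf{Step 4: the boundary.} Homogeneous elements of $R$ which form a basis of $\m/\m^2$ have unit Jacobian. By Lemma \ref{l-jacobian}, it suffices to show that the $x_i$ with $a_i=1$ are linearly independent in $\m/\m^2$.

Suppose not. After renumbering, there is $j\geq1$ such that $a_1=\dots=a_j=1$, the elements $x_1,\dots,x_{j-1}$ are independent, and $x_j$ lies in their span modulo $\m^2$. Complete $x_1,\dots,x_{j-1}$ to a homogeneous basis of $\m/\m^2$. Let $v'$ be the monomial valuation with weight $2$ on $x_1,\dots,x_{j-1}$, weight $1$ on the rest of the basis, and weight $0$ on $u$. Then $v'(x_i)\ge2$ for $i\le j$ and $v'(x_i)\ge1$ for all $i$. By (d) and Lemma \ref{l-lower},
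\[ d+j-1=A(v';\Omega)\ge j+\sum a_i. \]
This contradicts $\sum a_i>d-1$.
\end{proof}

\begin{remark}
The strict inequality in Theorem \ref{t-toric} is needed. A smooth quadric of dimension $n\ge3$ with $n$ general hyperplane sections has $\sum a_i=\dim X+\rho'-1$, and it is not toric.
\end{remark}

\subsection{Units on log Calabi--Yau varieties}\label{ss-units}

\begin{proof}[Proof of Corollary \ref{c-units}]
Let $N$ be the number of components of $D$, and let $\rho_0\ge\rho=\rho'$ be the rank of their span in $\Cl(X)$. The group $\MO(X\setminus D)^\times/k^\times$ has rank $N-\rho_0$. By Theorem \ref{t-main}, this is at most $\dim X-\alb(X)$.

If $N-\rho_0=\dim X$, then Theorem \ref{t-toric} shows that $X$ is toric and that $D$ is contained in the toric boundary. They are equal because $K_X+D\sim_\Q0$. The converse is clear.
\end{proof}

\section{Torsion in class groups of log Fano varieties}\label{s-examples}

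Our examples are quotients of projective bundles over $\PP^1$ by a foliation. For $p=2$ they are models of the Keel--McKernan surfaces.

Let $\mathcal G$ be a $p$-closed foliation of rank one on a normal variety $Y$, with quotient $\pi\colon Y\to X$. We recall from \cite{RS76, Eke87} that $\pi^*K_X\sim K_Y+(p-1)K_{\mathcal G}$. Moreover, a prime divisor $E$ with image $E'$ satisfies $\pi^*E'=\mu E$, where $\mu=1$ if $E$ is invariant and $\mu=p$ otherwise.

Suppose that $Y$ is smooth. Let $E$ be a divisor over $Y$, let $\partial$ generate $\mathcal G$ at its centre, and put
\[ \tau(E)=\sup_{f\ne0}\,(\ord_Ef-\ord_E\partial f). \]
If $\partial$ vanishes to order $o$ along $E$, then $\tau(E)$ is $-o$ for invariant $E$ and $1-o$ otherwise. Applying the formulas above on a model containing $E$, we find that the usual log discrepancies satisfy
\begin{equation}\label{e-quotient}
\mu\,A_{X,\Gamma}(E')=A_Y(E)+(p-1)\tau(E)-\ord_E\pi^*\Gamma
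\end{equation}
for every $\Q$-divisor $\Gamma$ on the $\Q$-factorial variety $X$.

\begin{proof}[Proof of Theorem \ref{t-examples}]
Note that $2\le r\le p$. Let $V$ be the space of binary forms of degree $r-1$, and let $\mathcal L\subset V^*\otimes\MO_{\PP^1}$ be the line subbundle given by evaluation. Fix a set $\Sigma\subset\PP^1$ of $s$ points. Let $\epsilon$ be a local generator of $\mathcal L$ and $\partial$ a local generator of $T_{\PP^1}(-\log\Sigma)$. Define $\mathcal E\subset V^*\otimes\MO_{\PP^1}$ as the span of $\epsilon,\partial\epsilon,\dots,\partial^{r-1}\epsilon$.

In an affine coordinate $t$ centred at a given point, we can take $\partial=t\,d/dt$ at points of $\Sigma$ and $\partial=d/dt$ elsewhere. This shows that $\mathcal E$ has rank $r$ and is stable under $\partial$. It is filtered by the number of derivatives. The $j$-th graded piece has degree $\deg\mathcal L-j(s-2)$, so the filtration splits.

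Let $Y=\PP(\mathcal E)$, with fibre $F$, and let $E_0,\dots,E_{r-1}$ be the relative hyperplanes defined by the summands. Then
\[ E_j\sim E_0+j(s-2)F,\qquad K_Y+\sum E_j\sim-2F. \]
The vector field $\partial$ is regular on $Y$ and has no divisorial zeros. It generates a $p$-closed foliation $\mathcal G$ with $K_{\mathcal G}\sim(s-2)F$. Let $\pi\colon Y\to X$ be the quotient. Put $\lambda=2(p-1)/(r(r-1))\le1$, and define $\Gamma\ge0$ on $X$ by
\[ \pi^*\Gamma=\lambda rE_0+(1-\lambda)\sum E_j. \]
Then $\pi^*(K_X+\Gamma)\sim_\Q-2F$.

Let $E$ be a divisor over $Y$, and write $\tau=\tau(E)$. We have $\tau\ge0$, since $\partial^p=\partial$ near $\Sigma$ and $\partial t=1$ elsewhere. So $X$ is klt by (\ref{e-quotient}). A local equation of $E_j$ is a combination of $\epsilon,\dots,\partial^j\epsilon$, so $\ord_EE_j\ge\ord_EE_0-j\tau$. Therefore
\[ \ord_E\pi^*\Gamma\le\sum_j\ord_EE_j+(p-1)\tau\le A_Y(E)+(p-1)\tau, \]
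and $(X,\Gamma)$ is log canonical.

It follows that $(X,\Delta)$ is klt for $\Delta=(1-\eps)\Gamma$ with $0<\eps<1$ rational. The pull-back of $-(K_X+\Delta)$ is $\Q$-linearly equivalent to $2F+\eps\pi^*\Gamma$. This is ample for small $\eps$, because $\pi^*\Gamma$ is ample over $\PP^1$.

The function field of $X$ is $k(\PP(V))(t^p)$, and $t^p$ defines a contraction $X\to\PP^1$. The fibres of $Y$ over $\Sigma$ are invariant, so the corresponding fibres of $X$ are $pF_1,\dots,pF_s$ with $F_i$ prime. A rational function with vertical divisor comes from the base. Hence $\sum b_iF_i$ is principal only if $p$ divides every $b_i$. The classes $F_i-F_s$ thus generate a subgroup $(\Z/p)^{s-1}\subset\Cl(X)$.
\end{proof}

\begin{remark}
For $s>r+1$, the $\Cl(X)$-graded Cox ring of $X$ is not reduced. Indeed, with $K=k(X)$, a localisation of it contains an algebra $K[T_1,\dots,T_{s-1}]/(T_i^p-f_i)$. This algebra is local and its degree over $K$ exceeds $[K^{1/p}:K]$, so it has nilpotents. This is why the rings of Subsection \ref{ss-rings} are graded by divisors.
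\end{remark}

\end{document}
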